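# CHARACTERISTIC POLYNOMIALS OF LATTICE POINTS AND ERGODIC THEORY

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction
§1 Intermediate groups
§2 Negative moments in a representation
§3 Parabolic subspaces of $W$
§4 Moments of the successive minima
§5 A quantitative analogue of the Oppenheim conjecture

## Introduction

This paper treats problems of Oppenheim type for the coefficients of the characteristic polynomial.

We fix $n\ge3$. The space $W$ is either $\mathrm{sl}(n)_{\mathbb R}$ or
$$\mathrm{su}(p,q)=\{X\in \mathrm{sl}(n)_{\mathbb C}\mid X^*J+JX=0\},\qquad J=\mathrm{diag}(I_p,-I_q),\quad p,q\ge1,\quad p+q=n.$$
Put $N=\dim W=n^2-1$. Let $\iota=1$ in the first case and $\iota=-\sqrt{-1}$ in the second. We define real forms on $W$ by
$$\det(z+\iota X)=z^n+c_2(X)z^{n-2}+\cdots+c_n(X).$$
Let $\chi=(c_2,\dots,c_n)$, $F=c_n$ and $Q(X)=\mathrm{tr}(X^2)$, so that $Q$ is a multiple of $c_2$.

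Let $\Lambda\subset W$ be a lattice and $\Lambda_{\rm pr}$ the set of its primitive points. A form is *rational* if a non-zero multiple of it has rational coefficients in a basis of $\Lambda$. Margulis [15] proved that irrational non-degenerate indefinite quadratic forms in at least three variables have dense values. Yukie [22, Theorem (5.2)] found the following cubic analogue, and further analogues were given in [20], [23].

**Theorem (0.1) (Yukie)** *If $n=3$ and $Q$ is irrational, then $F(\Lambda_{\rm pr})$ is dense in $\mathbb R$.*

This leaves three questions.

(1) For exactly which lattices are the values of $F$ dense?
(2) When can all the coefficients be approximated simultaneously?
(3) How many lattice points have their characteristic polynomial in a given bounded set?

For a single quadratic form, Dani–Margulis [5] obtained the sharp lower bound in (3), and Eskin–Margulis–Mozes [7] obtained the asymptotic formula. The signatures $(2,2)$ and $(2,1)$ are exceptional: one needs a Diophantine condition, and certain rational subspaces must be discarded. These cases were settled in [8] and by W. Kim [12]. The latter is the case $W=\mathrm{sl}(2)_{\mathbb R}$ of our problem.

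In higher degree, Kim–Oh [13] recently proved an asymptotic formula for the determinant on Diophantine lattices in the full matrix space, using the action of $\mathrm{SL}(n)\times\mathrm{SL}(n)$. That action does not preserve $W$. Characteristic polynomials have been studied for integral matrices [9], and for almost all members of a family of maps on $3\times3$ matrices [11]. We know of no answer to (3) for an individual lattice as in (0.1).

Let $H\subset\mathrm{SL}(W)$ be the connected adjoint group of $W$, and $K\subset H$ the maximal compact subgroup coming from unitary matrices. We use the following theorem ([17], [18, Proposition 3.2], [19, Corollary 1.2]).

**Theorem (0.2) (Ratner, Shah)** *There is a connected closed group $H\subset S\subset\mathrm{SL}(W)$ such that $\overline{H\Lambda}=S\Lambda$ in the space of lattices, and $S\Lambda$ carries an $S$-invariant probability measure $m_S$. The Lie algebra of $S$ is defined over $\mathbb Q$ with respect to $\Lambda$. As $g\to\infty$ in $H$, the image of the Haar probability measure of $K$ under $k\mapsto gk\Lambda$ converges to $m_S$.*

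Define an $S$-invariant measure $\nu$ on $W$ by
$$\nu(f)=\int_{S\Lambda}\ \sum_{X\in\Lambda'_{\rm pr}}f(X)\,dm_S(\Lambda').$$
If $S=\mathrm{SL}(W)$, Siegel's formula says that $\nu$ is Lebesgue measure divided by $\zeta(N)\,\mathrm{covol}(\Lambda)$.

**Definition (0.3)** (1) *Let $x$ be the list of real and imaginary parts of the entries of a basis of $\Lambda$. We call $\Lambda$ Diophantine if for every $d$ there are $c,\kappa>0$ such that each integral polynomial $f$ of degree at most $d$ satisfies $f(x)=0$ or $|f(x)|\ge c\|f\|^{-\kappa}$.*

(2) *A subspace $L\subset W$ is rational if it is spanned by $L\cap\Lambda$, and its covolume is that of $L\cap\Lambda$. It is parabolic if $\mathfrak n\subset L\subset\mathfrak p$ for a proper parabolic subalgebra $\mathfrak p\subset W$ with nilradical $\mathfrak n$.*

Every lattice of matrices with algebraic entries is Diophantine, by Liouville's inequality. So is almost every lattice, by the Borel–Cantelli lemma.

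We order matrices by the height
$$\mathrm{ht}(X)=\Big(\sum_{j=0}^{n-1}\|X^j\|^2\Big)^{1/2},\qquad \|X\|^2=\mathrm{tr}(X^*X).$$
Where $\chi$ is bounded, this is comparable to $1+\|d\chi_X\|$, just as the norm is comparable to the gradient of a non-degenerate quadratic form. For $\Omega\subset\mathbb R^{n-1}$ put
$$R_T=\{X\in W\mid \chi(X)\in\Omega,\ \mathrm{ht}(X)<T\}.$$
The order of growth will be
$$\omega(T)=\begin{cases}T^{n^2/4}&W=\mathrm{sl}(n)_{\mathbb R},\ n\text{ even},\\ T^{(n^2-1)/4}\log T&W=\mathrm{sl}(n)_{\mathbb R},\ n\text{ odd},\\ T^{pq}&W=\mathrm{su}(p,q).\end{cases}$$
A matrix is *regular* if it has a cyclic vector. The first theorem below answers (1) and (2). The second is the main result.

**Theorem (5.1)** (1) *$F(\Lambda_{\rm pr})$ is dense in $\mathbb R$ if and only if $F$ is irrational.*

(2) *$\chi(\Lambda_{\rm pr})$ is dense in $\chi(W)$ if and only if $Q$ is irrational and, when $n=4$, $c_3$ is irrational too. This happens exactly when $S=\mathrm{SL}(W)$.*

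**Theorem (5.2)** *Suppose that $\Lambda$ is Diophantine and $F$ is irrational. Let $\Omega$ be a bounded semialgebraic set and $0<\gamma\le\gamma_0$, where $\gamma_0>0$ depends only on $W$. Let $\mathcal N(T)$ be the number of points of $\Lambda_{\rm pr}\cap R_T$ which lie in no parabolic rational subspace of covolume at most $T^\gamma$. Then*
$$\mathcal N(T)=\nu(R_T)+o(\omega(T))=\big(c(\Lambda,\Omega)+o(1)\big)\,\omega(T).$$
*The constant $c(\Lambda,\Omega)$ is positive if the interior of $\Omega$ contains $\chi(Y)$ for some regular $Y$ in the support of $\nu$.*

For example, let $\Lambda$ be any algebraic lattice as in (0.1). Then the pair $(Q,F)$ falls in any given non-empty bounded open rectangle at asymptotically $cT^2\log T$ of these points for $\mathrm{sl}(3)_{\mathbb R}$, and $cT^2$ for $\mathrm{su}(2,1)$, with $c>0$.

Both theorems also cover lattices excluded by (0.1). One is obtained from $\mathrm{sl}(3)_{\mathbb Z}$ by multiplying the $(1,2)$-entries by $\sqrt2$ and dividing the $(2,1)$-entries by $\sqrt2$. Here $Q$ is rational and $F$ is not.

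Sometimes no point is discarded. Let $\Lambda\subset\mathrm{sl}(n)_{\mathbb R}$ consist of all $Y+2^{1/4}Z$ with $Y,Z\in\mathrm{sl}(n)_{\mathbb Z}$, $Y$ symmetric and $Z$ skew. The Galois conjugate of $Q$ is definite, so $Q$ is non-degenerate on every rational subspace. But $Q$ is degenerate on every parabolic subspace. In general, neither the discarding nor the Diophantine condition can be omitted (Proposition (5.7)).

The plan of the proof comes from [7], [8], [12], [13]. One bounds a moment of order greater than one for a height function which ignores the exceptional subspaces. As in [13], we ignore their subspaces as well, and we use quantitative non-divergence to avoid nearly exceptional ones. Here the bound is needed in every direction of the Weyl chamber, and also when $H\Lambda$ is not dense. We obtain it from an estimate valid in all representations (§2) and a descending induction on the dimension (§4).

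## §1 Intermediate groups

Let $\mathfrak h,\mathfrak s$ be the Lie algebras of $H,S$. The following is contained in Dynkin's classification [6]; see also [16]. For $n=3$ it is Proposition (4.3) of [22].

**Proposition (1.1) (Dynkin)** *The Lie algebras between $\mathfrak h_{\mathbb C}$ and $\mathrm{sl}(W_{\mathbb C})$ are $\mathfrak h_{\mathbb C}$, $\mathrm{so}(Q)_{\mathbb C}$, $\mathrm{sl}(W_{\mathbb C})$ and, for $n=4$ only, $\mathrm{sl}(6)_{\mathbb C}$ acting on $W_{\mathbb C}\cong\mathrm{so}(6)_{\mathbb C}\cong\wedge^2\mathbb C^6$.*

In the last case $c_3$ is a multiple of the Pfaffian.

**Corollary (1.2)** (1) *If $F$ is irrational, then $S\ne H$.*

(2) *$S=\mathrm{SL}(W)$ if and only if $Q$ is irrational and, when $n=4$, so is $c_3$.*

(3) *If $S\neq H$, a bounded set meets only finitely many orbits $SX$ with $X\in\Lambda_{\rm pr}$.*

*Proof.* Suppose $S=H$. Choose $g\in\mathrm{GL}(W_{\mathbb C})$ with $g\,\mathrm{sl}(n)_{\mathbb Z}=\Lambda$. Since $g^{-1}\mathfrak h_{\mathbb C}g$ is defined over $\mathbb Q$, the element $g^\sigma g^{-1}$ normalizes $\mathfrak h_{\mathbb C}$ for every $\sigma\in\mathrm{Aut}(\mathbb C)$. By Schur's lemma it is a scalar times an automorphism of $\mathrm{sl}(n)_{\mathbb C}$. Automorphisms preserve $\det$ up to sign. So $\det\circ g$ is proportional to all its conjugates, and $F$ is rational. This proves (1).

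If $\mathfrak s_{\mathbb C}$ is $\mathrm{so}(Q)_{\mathbb C}$ or $\mathrm{sl}(6)_{\mathbb C}$, then $Q$ or $c_3$ respectively spans the $\mathfrak s$-invariant forms of its degree, and is therefore rational. Conversely, a rational $H$-invariant form has a discrete set of values, and this prevents $H\Lambda$ from being dense. This proves (2).

Statement (3) is clear for $\mathrm{SL}(W)$. In the other two cases the rational invariant has discrete values on $\Lambda$. Each of its level sets consists of finitely many orbits over $\mathbb C$, hence also over $\mathbb R$. □

## §2 Negative moments in a representation

Let $W_{\mathbb Q}$ be the set of matrices in $W$ with entries in $\mathbb Q(\sqrt{-1})$. Choose a maximal abelian subspace $\mathfrak a$ of Hermitian matrices in $W\cong\mathfrak h$ which is split over $\mathbb Q$. Choose a closed chamber $\mathfrak a^+$ and put $A^+=\exp\mathfrak a^+$. The root spaces are $\mathfrak h_\alpha$, their dimensions are $m_\alpha$, and $2\rho=\sum_{\alpha>0}m_\alpha\alpha$.

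For $g=\mathrm{Ad}(h)\in H$, the operator norm $\|g\|$ on $W$ equals $|h||h^{-1}|$, where $|h|$ is the operator norm on $\mathbb C^n$. Representations are real and finite dimensional, with inner products for which $K$ is orthogonal and $\mathfrak a$ is symmetric. We write $|E|$ for the Haar probability measure of $E\subset K$. The positive constants $c,C,\kappa$ may change from line to line.

Define
$$\Pi=\Big\{\mu\in\mathfrak a^*\ \Big|\ \mu(\xi)\le\sum_{\alpha>0}m_\alpha|\alpha(\xi)|\text{ for all }\xi\in\mathfrak a\Big\},$$
$$\Sigma(\mu)=\{\alpha>0\mid\langle\mu,\alpha\rangle<0\},\qquad \beta_\mu=\sum_{\alpha\in\Sigma(\mu)}m_\alpha\alpha .$$
All weights of all $\wedge^iW$ lie in $\Pi$. The next lemma is a form of a known convexity property of $2\rho$ (compare [3]).

**Lemma (2.1)** *If $\mu\in\Pi$, then $\mu+\beta_\mu\ge0$ on $\mathfrak a^+$.*

*Proof.* Positive scaling does not change $\beta_\mu$, so we may assume that $\mu$ is interior to $\Pi$. The function $\sum_{\alpha>0}m_\alpha\log\cosh\alpha(x)-\mu(x)$ on $\mathfrak a$ is then strictly convex and tends to infinity. At its unique minimum $x$,
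$$\mu=\sum_{\alpha>0}m_\alpha\tanh(\alpha(x))\,\alpha .$$
If $\alpha(x)<0$, comparing $x$ with its reflection in $\alpha$ gives $\langle\mu,\alpha\rangle<0$. So negative coefficients occur only for $\alpha\in\Sigma(\mu)$, and they are at least $-m_\alpha$. □

The following standard device (compare [7, §5]) allows us to restart a trajectory at an intermediate time.

**Lemma (2.2)** *There are a compact set $\mathcal C\subset H$ and a neighborhood $\mathcal O$ of $1$ in $K$ with the following property. To $b\in A^+$ and $k'\in\mathcal O$ one can continuously associate $\tilde k\in K$ so that*

(1) *$b'\tilde k\in\mathcal Cb'$ whenever $b',\,b'^{-1}b\in A^+$,*

(2) *$ab\tilde k\in\mathcal C\,ak'b$ for all $a\in A^+$.*

*Proof.* Let $U$ be the unipotent group of the positive roots and $P^-$ the opposite minimal parabolic subgroup. For $k'$ near $1$ write $k'=p_1u$, with $p_1\in P^-$ and $u\in U$ bounded. Then $b^{-1}ub$ is bounded. Let $b^{-1}ub=p_2\tilde k$ be its Iwasawa decomposition, with $p_2\in P^-$. Conjugation by $A^+$ keeps bounded subsets of $P^-$ bounded, and conjugation by $(A^+)^{-1}$ does the same for $U$. Both statements follow. □

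For fixed $b$, the invariance of Haar measure gives
$$\int_Kf(k)\,dk=|\mathcal O|^{-1}\int_K\int_{\mathcal O}f(\tilde kk)\,dk'\,dk. \tag{2.3}$$

Let $V$ be a representation. We call $\xi\in\mathfrak a^+$ *generic* if it separates the weights of $V$ and also separates the roots. Put $a_t=\exp t\xi$.

**Lemma (2.4)** *Let $\xi$ be generic. Let $\ell$ be a continuous function on $[0,t]$ with $\ell(0)=0$, made of $l$ linear pieces of lengths $t_j$ and slopes $\mu_j(\xi)$, where the $\mu_j$ are weights of $V$. Put*
$$E(v,\ell,C)=\{k\in K\mid |\log(\|a_rkv\|/\|v\|)-\ell(r)|\le C\text{ for }0\le r\le t\}.$$
*Then $|E(v,\ell,C)|\ll\exp(-\sum_jt_j\beta_{\mu_j}(\xi))$, with a constant depending only on $V,\xi,l,C$.*

*Proof.* First let $l=1$ and $\mu=\mu_1$. We may assume that $\|v\|=1$ and $t$ is large. For $k\in E=E(v,\ell,C)$, the condition at $r=t$ gives
$$\|(kv)_\lambda\|\ll e^{-t(\lambda-\mu)(\xi)} \tag{2.5}$$
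for each weight $\lambda$. So at $r=t/2$ every component other than the $\mu$-component is $o(e^{t\mu(\xi)/2})$. It follows that $\|(kv)_\mu\|\gg1$.

Fix $k_0\in E$ and put $w=k_0v$. For $\alpha\in\Sigma(\mu)$ and $Y\in\mathfrak h_\alpha$,
$$\|Yw_\mu\|^2=\|Y^*w_\mu\|^2-\langle\mu,\alpha\rangle\|Y\|^2\|w_\mu\|^2\gg\|Y\|^2 .$$
Let $\pi_\alpha:V\to\mathfrak h_\alpha$ be the projection to $V_{\mu+\alpha}$ followed by a bounded left inverse of $Y\mapsto Yw_\mu$. Consider the map
$$K\ni k\mapsto(\pi_\alpha(kw))_{\alpha\in\Sigma(\mu)}.$$
Let $Y\in\mathfrak h_{\alpha'}$ with $\alpha'\in\Sigma(\mu)$. The derivative of this map at $1$ in the direction $Y-Y^*$ has $\alpha$-component
$$\pi_\alpha(Yw_{\mu+\alpha-\alpha'}-Y^*w_{\mu+\alpha+\alpha'}).$$
This is always $O(\|Y\|)$. By (2.5) it is $Y+o(\|Y\|)$ if $\alpha=\alpha'$, and $o(\|Y\|)$ if $\alpha(\xi)>\alpha'(\xi)$. So the derivative is block unitriangular up to $o(1)$, and has a bounded right inverse.

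The second derivatives are bounded. Hence, on a ball of fixed radius, the map sends Haar measure to a measure of bounded density. By (2.5) it sends $Ek_0^{-1}$ into a box of volume $O(e^{-t\beta_\mu(\xi)})$. Covering $E$ by boundedly many such balls with centers in $E$ proves the case $l=1$.

For $l>1$, let $\ell'$ be the first piece of $\ell$ and $\ell''(r)=\ell(t_1+r)-\ell(t_1)$. Apply Lemma (2.2) with $b=a_{t_1}$. If $\tilde kk\in E(v,\ell,C)$, then $k\in E(v,\ell',C')$ and $k'\in E(bkv,\ell'',C')$, where $C'$ depends only on $C$ and $V$. Now use (2.3) and induction. □

**Proposition (2.6)** *Let $s>0$, and suppose that $s\mu\in\Pi$ for every weight $\mu$ of $V$. Then for $\epsilon>0$, $a\in A^+$ and $v\ne0$,*
$$\int_K\|akv\|^{-s}dk\ll_\epsilon\|a\|^\epsilon\|v\|^{-s}.$$

*Proof.* Let $\xi$ be generic and $\|v\|=1$. The function $\log\|a_rkv\|$ is within $O(1)$ of $\max_\mu(r\mu(\xi)+\log\|(kv)_\mu\|)$, which has at most $\dim V$ linear pieces. Rounding the break points to integers, we cover $K$ by $O((1+t)^{\dim V})$ sets $E(v,\ell,C)$ with a fixed $C$. By Lemmas (2.4) and (2.1), the integral of $\|a_tkv\|^{-s}$ over each of them is
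$$\ll\exp\Big(-\sum_jt_j(s\mu_j+\beta_{\mu_j})(\xi)\Big)\le1 .$$

This gives a polynomial bound in $t$ on each generic ray. Moving $\xi$ by $\delta$ changes norms by a factor $e^{O(\delta t)}$. So a sufficiently fine finite net of generic directions gives the proposition. □

We need two more facts. Let $v^\circ$ be the component of $v$ orthogonal to the $H$-fixed vectors. Then
$$\sup_{k\in K}\|akv\|\gg\max(\|v\|,\ \|a\|^c\|v^\circ\|)\qquad(a\in A^+). \tag{2.7}$$
It suffices to check this for a non-trivial irreducible $V$, with highest weight $\lambda$. By the Iwasawa decomposition, $\sup_k\|(kv)_\lambda\|$ is a norm on $V$. Moreover $e^{\lambda(\log a)}\ge\|a\|^c$, because $H$ is simple.

Since $W$ is irreducible, compactness of the Grassmannian gives $\|v^\circ\|\gg\|v\|$ for decomposable $v\in\wedge^iW$, $0<i<N$.

The second fact is [14, Proposition 3.4 and Theorem 5.2]. These results apply because the squared norms below lie in a fixed finite dimensional space of analytic functions on the connected group $K$.

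**Theorem (2.8) (Kleinbock–Margulis)** *There are $c,C$, depending only on $V$, such that the following hold for $\epsilon>0$ and any injective linear map $f$ from $V$ to a Euclidean space.*

(1) *For $v\neq0$, $\ |\{k\mid\|fkv\|\le\epsilon\sup_{k'}\|fk'v\|\}|\le C\epsilon^c$.*

(2) *Let $\Delta\subset V$ be a discrete subgroup and $r>0$. Suppose that $\sup_k\mathrm{covol}(fk\Delta')\ge r^{\mathrm{rank}\,\Delta'}$ for every non-zero primitive subgroup $\Delta'\subset\Delta$. Then the set of $k$ for which $fk\Delta$ has a non-zero vector of length at most $\epsilon r$ has measure at most $C\epsilon^c$.*

## §3 Parabolic subspaces of $W$

Fix $0<i<N$. For a subspace $L$, let $v_L$ be a generator of its top exterior power. If $L$ is rational we take the wedge of a lattice basis, so that $\|v_L\|$ is its covolume.

In $\wedge^iW$, Proposition (2.6) reaches the exponent $1$. To go further we use a covariant.

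**Proposition (3.1)** *There are a representation $V'$, a number $s_2>1$, and an equivariant homogeneous polynomial map $\Phi:\wedge^iW\to V'$ of some degree $d$, defined over $\mathbb Q$ with respect to $W_{\mathbb Q}$, such that*

(1) *$(s_2/d)\mu\in\Pi$ for every weight $\mu$ of $V'$,*

(2) *if $\Phi(v_L)=0$, then $L$ is parabolic.*

*Proof.* Let $\xi_1,\dots,\xi_r$ span the edges of $\mathfrak a^+$, and let $\mathfrak p_j\supset\mathfrak n_j$ be the corresponding maximal parabolic subalgebras and their nilradicals. The eigenvalues of $\xi_j$ on $\wedge^iW_{\mathbb C}$ are at most $2\rho(\xi_j)$. Let $V_j$ be the eigenspace, possibly zero, for this value. Then $v_L\in V_j$ if and only if $\mathfrak n_{j\mathbb C}\subset L\subset\mathfrak p_{j\mathbb C}$.

The cone $Z_j=H_{\mathbb C}V_j$ is defined over $\mathbb Q$. It is closed because $V_j$ is stable under a parabolic subgroup. Choose $d_0$ so that each $Z_j$ is cut out by the space $I_j$ of real forms of degree $d_0$ vanishing on it. Let $\Phi$ be the tensor product of the evaluation maps $\wedge^iW\to I_j^*$, so that $d=rd_0$. Its complex zero set is $\bigcup Z_j$.

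Each weight $\mu$ of $I_j^*$ satisfies $\mu(\xi_l)\le2d_0\rho(\xi_l)$ for all $l$. The inequality is strict for $l=j$. Indeed, a non-zero form of $\xi_j$-eigenvalue $-2d_0\rho(\xi_j)$ involves only the coordinates of $V_j$, and so cannot vanish on $V_j$. Thus every weight of $V'=\bigotimes I_j^*$ satisfies $\mu(\xi_l)<2d\rho(\xi_l)$ for all $l$. The set of weights is invariant under the Weyl group, so (1) follows.

If $L$ is real and $v_L\in Z_j$, then $\mathfrak n\subset L_{\mathbb C}\subset\mathfrak p$ for some $H_{\mathbb C}$-conjugate $\mathfrak p$ of $\mathfrak p_{j\mathbb C}$. Hence $\mathfrak n\subset\bar{\mathfrak p}$. Therefore $\mathfrak p\cap\bar{\mathfrak p}=(\mathfrak p\cap\bar{\mathfrak p})+\mathfrak n$ is parabolic [2, 4.4]. The subalgebras $\mathfrak p$ and $\bar{\mathfrak p}$ are $H_{\mathbb C}$-conjugate and contain a common Borel subalgebra, so they are equal. This proves (2). □

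**Corollary (3.2)** *Let $v\in\wedge^iW$ be non-zero and decomposable, and $a\in A^+$.*

(1) *For $0<s<1$ there is $c(s)>0$ with $\int_K\|akv\|^{-s}dk\ll_s\|a\|^{-c(s)}\|v\|^{-s}$.*

(2) *For a fixed $s_1>1$, $\ \int_K\|akv\|^{-s_1}dk\ll\|a\|^{-c}\|\Phi(v)\|^{-s_1/d}$.*

*Proof.* By (2.7) and Theorem (2.8)(1), statement (1) holds for all small $s$. Interpolate with the case $s=1$ of Proposition (2.6), using Hölder's inequality. This gives (1) for all $s<1$.

Since $\|\Phi(w)\|^{1/d}\ll\|w\|$, Proposition (2.6) for $V'$ gives
$$\int_K\|akv\|^{-s_2}dk\ll_\epsilon\|a\|^\epsilon\|\Phi(v)\|^{-s_2/d}.$$
Interpolating this with (1) gives (2) for any $s_1\in(1,s_2)$. □

We now show that $\Phi$ is rarely small on subspaces of bounded covolume.

**Lemma (3.3)** *If $S\neq H$, then $\Phi$ does not vanish identically on $Sv_L$ for any subspace $L$ of dimension $i$.*

*Proof.* Suppose that it does. Let $\mathcal Z$ be the closure of the $S_{\mathbb C}$-orbit of $L_{\mathbb C}$ in the Grassmannian. It is irreducible, so all its members satisfy $\mathfrak n\subset L'\subset\mathfrak p$ with $\mathfrak p$ in a single conjugacy class. This class has dimension $m=\dim\mathfrak n\ge1$. Note that $\mathfrak n=\mathfrak p^\perp$ with respect to $Q$.

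Suppose $\mathfrak s\supset\mathrm{so}(Q)$. Then $\mathcal Z$ contains a closed $\mathrm{SO}(Q)_{\mathbb C}$-orbit. Its members are stable under Borel subgroups, and hence are isotropic or coisotropic. Taking orthogonal complements if necessary, we may assume that they are isotropic, of dimension $i$ with $m\le i\le N/2$.

The variety of isotropic $i$-spaces has dimension $i(N-i)-i(i+1)/2$. So those containing a given $\mathfrak n$ have codimension $m(N-i-(m+1)/2)$. This exceeds $m$ because $N\ge8$. An $m$-dimensional family of such subvarieties cannot cover the orbit, a contradiction.

Suppose $\mathfrak s_{\mathbb C}=\mathrm{sl}(6)_{\mathbb C}$. Take an orthonormal basis $(e_j)$ of $\mathbb C^6$ for the form defining $\mathrm{so}(6)$. Some member of $\mathcal Z$ is fixed by the diagonal torus, and so is spanned by vectors $e_j\wedge e_l$. Then $Q$ is non-degenerate on it, although $\mathfrak n$ lies in its radical. This is again a contradiction. □

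**Proposition (3.4)** *Suppose that $\Lambda$ is Diophantine and $S\ne H$, and fix $C$. For $b\in A^+$ and $0<\epsilon<1$, the set of $k$ for which some rational $L$ of dimension $i$ satisfies*
$$\|bkv_L\|\le C,\qquad\|\Phi(bkv_L)\|\le\epsilon$$
*has measure $O(\epsilon^c+\|b\|^{-c})$.*

*Proof.* Let $\mathcal E=(\wedge^iW)^{\otimes d}$, with the lattice $(\wedge^i\Lambda)^{\otimes d}$. Polarization gives an equivariant linear map $\phi:\mathcal E\to V'$ with $\phi(v^{\otimes d})=\Phi(v)$. Let $M_0$ be the largest $H$-stable subspace of $\ker\phi$ which is rational for this lattice.

The space $M_0$ is $S$-stable. Indeed, let $\Gamma=\mathrm{SL}(\Lambda)$. The orbit $\Gamma v_{M_0}$ is closed and discrete. So the set of $g$ with $g^{-1}v_{M_0}\in\Gamma v_{M_0}$ is closed. It contains $H\Gamma$, and hence $S$. As $S$ is connected, it fixes $v_{M_0}$. By Lemma (3.3), it follows that $v_L^{\otimes d}\notin M_0$ for all $L$.

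Let $\Delta$ be the image of the lattice in $\mathcal E/M_0$, and put $f(x)=(bx,\epsilon^{-1}\phi(bx))$ on this quotient. For each $k$ in the set to be estimated, $fk\Delta$ contains a non-zero vector of length $O(1)$.

The non-zero primitive subgroups $\Delta'\subset\Delta$ correspond to the rational subspaces $M\supsetneq M_0$. Put $D_M=\sup_k\mathrm{covol}(fk\Delta')$. By (2.7),
$$D_M\gg\sup_k\|bkv_M\|\gg\max(\|v_M\|,\ \|b\|^c\|v_M^\circ\|).$$

Suppose that $M$ is not $H$-stable. Then $Zv_M\ne0$ for some $Z$ in a fixed basis of $W_{\mathbb Q}\subset\mathfrak h$. Up to a fixed denominator, the coordinates of $Zv_M$ are integral polynomials in the numbers $x$ of (0.3), with bounded degree and coefficients $O(\|v_M\|)$. Therefore $\|v_M^\circ\|\gg\|Zv_M\|\gg\|v_M\|^{-\kappa}$.

Suppose that $M$ is $H$-stable. Then $\phi|_M\neq0$. By Minkowski's theorem, $M$ is spanned by lattice vectors of length $O(\|v_M\|)$. Applying (0.3) to their images gives $\|\phi|_M\|\gg\|v_M\|^{-\kappa}$. Since $bk$ preserves $M/M_0$ and its volume, $D_M\gg\epsilon^{-1}\|v_M\|^{-\kappa}$.

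Put $y=\min(\|b\|,\epsilon^{-1})$. In both cases
$$D_M\gg\max(\|v_M\|,\ y^c\|v_M\|^{-\kappa})\ge y^{c/(1+\kappa)}.$$
So Theorem (2.8)(2) applies with $r$ a constant times a positive power of $y$. □

## §4 Moments of the successive minima

For $g\in H$, let $\lambda_1(g)\le\dots\le\lambda_N(g)$ be the successive minima of $g\Lambda$. Choose, measurably in $g$, independent $X_1,\dots,X_N\in\Lambda$ with $\|gX_j\|=\lambda_j(g)$. Put
$$L_i(g)=\langle X_1,\dots,X_i\rangle,\qquad w_i(g)=gv_{L_i(g)},\qquad\alpha_i(g)=\|w_i(g)\|^{-1}.$$
Then $\alpha_0=1$, $\alpha_N$ is constant, and $\alpha_i\asymp(\lambda_1\cdots\lambda_i)^{-1}\gg1$ by Minkowski's theorem. Constants may depend on $\Lambda$.

The moment bounds below are trivial for bounded $a\in A^+$. So we write $a=a_t=\exp t\xi$, with $t$ a positive integer, $\xi\in\mathfrak a^+$ and $1\le\|\xi\|\le2$. All estimates are uniform in $\xi$ and $t$.

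The next lemma replaces the system of inequalities of [7].

**Lemma (4.1)** *There is a constant $C$ with the following property. Let $0<i<N$, and let $G_\tau$ be the set of $k$ such that $\alpha_i^2\le C\alpha_{i-1}\alpha_{i+1}$ at $a_\tau k$. If $\psi\ge0$ is a function on rational subspaces and $f\ge0$ is non-increasing, then*
$$\int_K\psi(L_i(a_tk))\,f(C\|w_i(a_tk)\|)\,dk\le C\sum_{\tau=0}^t\int_{G_\tau}\psi(L_i(a_\tau k))\int_Kf(\|a_{t-\tau}k'w_i(a_\tau k)\|)\,dk'\,dk .$$

*Proof.* Call $\lambda_{i+1}/\lambda_i$ the *gap*. It is comparable to $\alpha_i^2/(\alpha_{i-1}\alpha_{i+1})$. Where it exceeds $1$, the space $L_i$ is uniquely determined and locally constant. Let $C_0=\max_{h\in\mathcal C}\|h\|$. Those $k$ for which the gap at $a_tk$ is at most $C_0^2$ are accounted for by the term $\tau=t$.

For any other $k$, let $\tau(k)$ be the least integer $\tau\ge0$ such that the gap at $a_rk$ exceeds $C_0^2$ for all $r\in[\tau,t]$. Then $L_i(a_rk)$ is constant on this interval. The gap at $r=\tau(k)$ is bounded, either by minimality or because $\tau(k)=0$.

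Apply (2.3), with $b=a_\tau$, to the integral over $\{\tau(k)=\tau\}$. Suppose $\tau(\tilde kk)=\tau$, and let $L=L_i(a_t\tilde kk)=L_i(a_\tau\tilde kk)$. By Lemma (2.2)(1), lengths at $a_\tau k$ and at $a_\tau\tilde kk$ differ by a factor at most $C_0$. Hence $L=L_i(a_\tau k)$, and $k\in G_\tau$ if $C$ is large. By Lemma (2.2)(2),
$$C\|a_t\tilde kkv_L\|\ge\|a_{t-\tau}k'w_i(a_\tau k)\|.$$
Summing over $\tau$ proves the lemma. □

**Proposition (4.2)** *For $0<s<1$ and all $i$, the integral $\int_K\alpha_i(ak)^sdk$ is bounded on $A^+$.*

*Proof.* Let $J_i=\max_{0\le\tau\le t}\int_K\alpha_i(a_\tau k)^sdk$, the maximum being over integers. Use Lemma (4.1) with $\psi=1$ and $f(x)=x^{-s}$. By Corollary (3.2)(1), the sum over $\tau$ is dominated by a geometric series. The Cauchy–Schwarz inequality then gives $J_i\le C_s\sqrt{J_{i-1}J_{i+1}}$.

So $\log J_i-i(N-i)\log C_s$ is convex in $i$. It is therefore bounded above by its values at $0$ and $N$, which do not depend on $a$. □

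Put $\psi_B(L)=0$ if $L$ is contained in a parabolic rational subspace of covolume at most $B$, and $\psi_B(L)=1$ otherwise.

**Theorem (4.3)** *Suppose that $\Lambda$ is Diophantine and $S\ne H$. For every $\gamma>0$ there is $s>1$ such that*
$$\int_K\psi_B(L_i(ak))\,\alpha_i(ak)^s\,dk\ll1$$
*for $1\le i\le N$, all $a\in A^+$ and all $B\ge\|a\|^\gamma$.*

*Proof.* We use descending induction on $i$. The case $i=N$ is trivial. Suppose that the statement holds for $i+1$ with an exponent $s'>1$. Write $\psi=\psi_B$, and note that $\psi(L_i)\le\psi(L_{i+1})$.

Choose $s''<1$ so close to $1$ that the number $u$ defined by $2/u=1/s'+1/s''$ exceeds $1$. By Hölder's inequality, Proposition (4.2) and the induction hypothesis,
$$\int_{G_\tau}\psi(L_i(a_\tau k))\,\alpha_i(a_\tau k)^u\,dk\ll1\qquad(\tau\le t). \tag{4.4}$$

For $y\ge2$, let $E$ be the set of $k$ with $\psi(L_i(a_tk))=1$ and $\alpha_i(a_tk)\ge y$. It suffices to prove $|E|\ll y^{-1-c}$. We may assume $E\ne\emptyset$, and then $y\ll\|a_t\|^N\le B^{N/\gamma}$.

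Fix $\delta>0$ with $s_1(1-\delta/d)>1$, and put
$$E_\tau=\{k\mid\psi(L_i(a_\tau k))=1,\ \|\Phi(w_i(a_\tau k))\|\le y^{-\delta}\}.$$
We claim that $|E_\tau|\ll y^{-\eta}$ for a fixed $\eta>0$.

Let $k\in E_\tau$ and $L=L_i(a_\tau k)$. Since $\|w_i\|\ll1$, we have $\|v_L\|\ll\|a_\tau\|^N$. If $\Phi(v_L)=0$, then $L$ is parabolic, and so $\|v_L\|>B\gg y^{\gamma/N}$. If $\Phi(v_L)\neq0$, the Diophantine condition gives
$$\|v_L\|^{-\kappa}\ll\|\Phi(v_L)\|\ll\|a_\tau\|^Cy^{-\delta}.$$
In either case $\|a_\tau\|\gg y^c$. The claim now follows from Proposition (3.4).

Apply Lemma (4.1) with $f$ the characteristic function of $(0,C/y]$. We bound the inner integral by Chebyshev's inequality. For $k\notin E_\tau$ we use Corollary (3.2)(2). For $k\in E_\tau$ we use Corollary (3.2)(1), with an arbitrary exponent $\theta<1$. Both bounds decay exponentially in $t-\tau$, so
$$|E|\ll_\theta y^{-s_1(1-\delta/d)}+y^{-\theta}\max_{\tau\le t}\int_{G_\tau\cap E_\tau}\alpha_i(a_\tau k)^\theta dk .$$

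By (4.4) and Hölder's inequality, the last integral is $\ll|E_\tau|^{1-1/u}\ll y^{-\eta(1-1/u)}$. Neither $\eta$ nor $u$ depends on $\theta$. We may therefore choose $\theta$ with $\theta+\eta(1-1/u)>1$, and the induction is complete. □

## §5 A quantitative analogue of the Oppenheim conjecture

We now prove the two theorems stated in the introduction.

*Proof of Theorem (5.1).* A rational form has discrete values, so the conditions are necessary. By Theorem (0.2), the closure of $\chi(\Lambda_{\rm pr})$ contains $\chi(SX)$ for every $X\in\Lambda_{\rm pr}$. So (2) follows from Corollary (1.2)(2).

Suppose that $F$ is irrational, so that $S\ne H$. Put $j=2$ if $\mathfrak s\supset\mathrm{so}(Q)$, and $j=3$ if $\mathfrak s_{\mathbb C}=\mathrm{sl}(6)_{\mathbb C}$. Each connected component of $\{c_j\neq0\}$ is an open cone, and so contains some $X\in\Lambda_{\rm pr}$. The level set of $c_j$ through $X$ in this cone is connected. It lies in $SX$, because $\mathrm{SO}(Q)_{\mathbb C}$ and $\mathrm{SL}(6)_{\mathbb C}$ are transitive on the respective non-zero complex level sets.

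It therefore suffices to find a connected subset of $\{c_j\ne0\}$ on which $F/|c_j|^{n/j}$ is unbounded above and below. For $\mathrm{sl}(n)_{\mathbb R}$, take the companion matrices with $c_j=1$.

In $\mathrm{su}(p,q)$ there is a Cartan subalgebra on which $\iota X$ has eigenvalues $x\pm\sqrt{-1}y,z_1,\dots,z_{n-2}$. The parameters are real and subject only to $2x+\sum z_l=0$. Here
$$F=(x^2+y^2)\prod z_l,\qquad c_2=y^2-x^2-\tfrac12\sum z_l^2 .$$
For $j=2$, take the set $c_2=1$, $y>0$, on which the $z_l$ are arbitrary.

For $j=3$ we have $c_3=(z_1+z_2)(y^2+(z_1-z_2)^2/4)$, and we take the set $z_1+z_2>0$, $y>0$. As $(y,z_1,z_2)$ tends to $(0,1,1)$ or $(1,1,-1)$, $c_3$ tends to $0$ while $F$ tends to $1$ or $-1$. □

We turn to Theorem (5.2) and assume its hypotheses. Let $\Lambda_T$ be the set of primitive points lying in no parabolic rational subspace of covolume at most $T^\gamma$. For an $S$-orbit $O\subset W$, let $\nu_O$ be the restriction of $\nu$ to $O$.

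**Lemma (5.3)** *Let $f\in C_c(W)$. The integral*
$$\int_K\sum_{X\in\Lambda_T\cap O}f(gkX)\,dk$$
*is bounded for $\|g\|\le T^2$. As $T\to\infty$ it tends to the finite limit $\nu_O(f)$, uniformly for $T^{1/2}\le\|g\|\le T^2$.*

*Proof.* Let $f$ be supported in the ball of radius $r$, and suppose that exactly $i$ successive minima of $gk\Lambda$ are at most $r$. Then there are $O(\alpha_i(gk))$ points $X\in\Lambda$ with $\|gkX\|\le r$, and all of them lie in $L_i(gk)$. So the integrand is $O(\sum_i\psi_{T^\gamma}(L_i)\alpha_i)$. By the Cartan decomposition and Theorem (4.3), applied with $\gamma/2$, it is bounded in $L^s(K)$ for some $s>1$.

Let $L$ be a proper rational subspace. By (2.7) and Theorem (2.8)(2), the set of $k$ for which $gk(L\cap\Lambda)$ has a non-zero point in the ball has measure $O(\|g\|^{-c})$. This is uniform in $L$, and $c$ depends only on $W$. There are $O(T^{2^N\gamma})$ rational subspaces of covolume at most $T^\gamma$. Take $\gamma_0=2^{-N-2}c$.

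For $\|g\|\ge T^{1/2}$, the integrand then agrees, outside a set of measure $o(1)$, with the value at $gk\Lambda$ of the function
$$\Lambda'\mapsto\sum_{X\in\Lambda'_{\rm pr}\cap O}f(X).$$
This function is continuous on $S\Lambda$. So Theorem (0.2) gives convergence in distribution, and the $L^s$ bound gives convergence of the means. □

**Lemma (5.4)** *There is a semialgebraic map $\sigma:W\to H$ with $\sigma(kX)=k\sigma(X)k^{-1}$ for $k\in K$, such that $\|\sigma(X)\|\le\mathrm{ht}(X)$ and $\sigma(X)X$ is bounded for $\chi(X)\in\Omega$.*

*Proof.* Let $P=\sum_{j<n}(X^j)^*X^j$ and $\tau=\mathrm{ht}(X)$. Then $1\le P\le\tau^2$. By the Cayley–Hamilton theorem, $X^*PX\le C^2P$ for $\chi(X)\in\Omega$. This says that $|P^{1/2}XP^{-1/2}|\le C$. For $\mathrm{sl}(n)_{\mathbb R}$ we take $\sigma(X)=\mathrm{Ad}(P^{1/2})$.

For $\mathrm{su}(p,q)$ put $P'=JP^{-1}J$. Then $\tau^{-2}\le P'\le1$, and $X^*J=-JX$ gives $X^*P'X\le C^2P'$. Let $G=P\#P'$ be the geometric mean.

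This operation is symmetric, monotone and homogeneous, and it commutes with inversion and unitary conjugation. It also satisfies $X^*(P\#P')X\le(X^*PX)\#(X^*P'X)$; see [1, Chapter 4]. Hence
$$JG^{-1}J=G,\qquad\tau^{-1}\le G\le\tau,\qquad X^*GX\le C^2G.$$
The first relation shows that $\log G\in W$. We take $\sigma(X)=\mathrm{Ad}(G^{1/2})$. □

Let $H_T=\{g\in H\mid\|g\|\le T\}$. Its Haar measure satisfies
$$\mathrm{vol}(H_T)\asymp\int_{\xi\in\mathfrak a^+,\ \|\exp\xi\|\le T}e^{2\rho(\xi)}d\xi\asymp\omega(T). \tag{5.5}$$
Indeed, for $\mathrm{sl}(n)_{\mathbb R}$ let $x_j\ge0$ be the values of the simple roots. The domain is $\sum x_j\le\log T$, and $2\rho=\sum j(n-j)x_j$. For $\mathrm{su}(p,q)$ with $p\ge q$, the domain is $\frac12\log T\ge x_1\ge\dots\ge x_q\ge0$, and $2\rho=2\sum(n+1-2j)x_j$.

*Proof of Theorem (5.2).* Fix a large $r$, and put
$$D(g,T)=\{gX\mid X\in R_T,\ g\sigma(X)^{-1}\in H_r\}.$$
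These sets form a semialgebraic family in a fixed ball. They are empty unless $g\in H_{rT}$, and $D(gk,T)=D(g,T)$ for $k\in K$. Moreover
$$\int_H1_{D(g,T)}(gX)\,dg=\mathrm{vol}(H_r)\,1_{R_T}(X).$$
Summing this over $\Lambda_T$, and integrating it against $\nu$, we get
$$\begin{aligned}\mathrm{vol}(H_r)\,\mathcal N(T)&=\int_{H_{rT}}\int_K\#\big(gk\Lambda_T\cap D(g,T)\big)\,dk\,dg,\\ \mathrm{vol}(H_r)\,\nu(R_T)&=\int_{H_{rT}}\nu(D(g,T))\,dg.\end{aligned}\tag{5.6}$$

By Corollary (1.2)(3), only finitely many orbits $O$ contribute. Each is a semialgebraic manifold, on which the invariant measure $\nu_O$ has a smooth semialgebraic density. The boundaries in $O$ of the sets $D(g,T)\cap O$ have lower dimension and bounded complexity. So, in a fixed compact part of $O$, their $\delta$-neighborhoods have measure $O(\delta)$, uniformly in $g$ and $T$ (see [21, Chapter 5]).

Given $\epsilon>0$, choose this compact part so that it carries all but $\epsilon/2$ of the $\nu_O$-mass of a slightly larger ball. Now take sums of members of a sufficiently fine partition of unity. We obtain a finite subset of $C_c(W)$ which contains, for every $g$ and $T$, functions with
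$$f^-\le1_{D(g,T)}\le f^+\ \text{ on }O,\qquad\nu_O(f^+-f^-)<\epsilon .$$

By Lemma (5.3), the inner integral in (5.6) is therefore bounded. It equals $\nu(D(g,T))+o(1)$ uniformly for $T^{1/2}\le\|g\|\le rT$. By (5.5),
$$\mathcal N(T)=\nu(R_T)+o(\omega(T)),\qquad\nu(R_T)\ll\omega(T).$$

By [4], the integral of a semialgebraic density over a semialgebraic family is a polynomial in globally subanalytic functions of the parameter and their logarithms. So $\nu(R_T)$ is either zero or asymptotic to a constant times $T^a(\log T)^b$. The bounded ratio $\nu(R_T)/\omega(T)$ therefore converges.

It remains to prove positivity. Let $e,e'\in\mathbb C^n$ be unit vectors on which the matrices of $\mathfrak a^+$ act by their largest and smallest eigenvalues. Let $Y_0\in\mathrm{supp}\,\nu$ be regular, with $\chi(Y_0)$ interior to $\Omega$. Since $H$ is Zariski dense in $H_{\mathbb C}$, we may move $Y_0$ by $H$ so that $e$ is cyclic for $Y_0$ and $e'$ is cyclic for $Y_0^*$. Let $\mathcal K$ be a compact neighborhood of $Y_0$ on which these two conditions hold and $\chi\in\Omega$.

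Let $a=\mathrm{Ad}(b)\in A^+$ with $b$ positive definite. Let $Y\in\mathcal K$ and $X=a^{-1}Y$, so that $\mathrm{ht}(X)\le C\|a\|$. Write $\sigma(X)=\mathrm{Ad}(hb)$. Then $hYh^{-1}$ is bounded, and so $\|hY^je\|\ll\|he\|$ for $j<n$. Since $e$ is cyclic, $|h|\ll\|he\|$. In the same way $|h^{-1}|\ll\|(h^*)^{-1}e'\|$. Therefore
$$|h||h^{-1}|\,\|a\|\ll\|hbe\|\,\|(h^*)^{-1}b^{-1}e'\|\le\|\sigma(X)\|\le C\|a\| .$$

Thus $\|a\sigma(X)^{-1}\|=|h||h^{-1}|$ is bounded, and we may assume that it is at most $r$. It follows that $D(a,T)\supset\mathcal K$ for $\|a\|<T/C$. Since $D(k_1ak_2,T)=k_1D(a,T)$, (5.6) gives
$$\nu(R_T)\gg\nu(\mathcal K)\,\mathrm{vol}(H_{T/C})\gg\omega(T).$$
This proves Theorem (5.2). □

Finally we show that the hypothesis of (0.1) alone does not imply the asymptotic formula. The argument adapts the counterexamples of [7].

**Proposition (5.7)** *Let $n=3$, and let $\Omega$ be a bounded open box containing $0$.*

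(1) *If the nilradical $\mathfrak n$ of a Borel subalgebra of $W$ is rational, it contains $\gg\omega(T)$ points of $\Lambda_{\rm pr}\cap R_T$.*

(2) *For a residual set of lattices, $Q$ is irrational, no rational subspace is parabolic, and $\limsup\mathcal N(T)/\omega(T)=\infty$.*

*Proof.* In a suitable unitary basis, $\mathfrak n$ consists of strictly upper triangular matrices, with entries $x,y$ next to the diagonal and $z$ in the corner. For $\mathrm{sl}(3)_{\mathbb R}$ these entries are real. For $\mathrm{su}(2,1)$, $y=-\bar x$ and $z$ is imaginary. On $\mathfrak n$ we have $\chi=0$ and
$$\mathrm{ht}^2=3+|x|^2+|y|^2+|z|^2+|xy|^2 .$$

So $\mathfrak n\cap R_T$ contains $\gg\omega(T)/T^2$ disjoint boxes of volume $\asymp T^2$, with sides between $T^{1/3}$ and $T$. (For $\mathrm{sl}(3)_{\mathbb R}$, let $x$ run over dyadic intervals.) By Möbius inversion, these boxes contain at least $(c+o(1))\,\omega(T)/\|v_{\mathfrak n}\|$ primitive points, where $c>0$ is absolute. Only $o(\omega(T))$ of these points lie in any given plane. This proves (1), and shows that the contributions of finitely many different $\mathfrak n$ add up.

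Suppose $\Lambda\subset W_{\mathbb Q}$. Then $\|v_{\mathfrak n}\|$ is comparable to an anticanonical height on the flag variety. There are $\gg B$ rational points of height at most $B$ by [10], so $\sum_{\mathfrak n}\|v_{\mathfrak n}\|^{-1}=\infty$. Hence $\#(\Lambda_{\rm pr}\cap R_T)/\omega(T)\to\infty$.

Such lattices are dense. So for each $m$, the condition that this ratio exceed $m$ for some $T>m$ defines an open dense set of lattices. Intersect these sets. Then remove the countably many nowhere dense sets on which $Q$ is rational or some rational subspace is parabolic. This proves (2). □

**Remark (5.8)** Theorem (5.2) gives no rate of convergence, and its proof uses the choice of height through Lemma (5.4). We have not proved the corresponding formula with $\|X\|$ in place of $\mathrm{ht}(X)$, nor a formula in which only $F$ is constrained. In the first problem the sets $D(g,T)$ would shrink polynomially with $T$, and in the second they would be unbounded. Lemma (5.3) applies to neither.
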